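\documentclass[reqno,a4paper,12pt]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{claim}[equation]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\Levi}{\mathcal L}
\newcommand{\M}{\mathcal M^{\mathrm{spc}}}
\newcommand{\PP}{\mathcal P}

\begin{document}

\title[The moduli space of pseudoconvex three-spheres]{The moduli space of strictly pseudoconvex embedded three-spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the moduli space of strictly pseudoconvex embedded spheres $S^3\subset\C^2$ is contractible. More generally, the space of such spheres in a Stein surface is homotopy equivalent to the surface. The proof combines holomorphic curves with a deformation procedure for families of pseudoconvex domains, in which each critical level is crossed along very thin strings. The procedure preserves embeddedness and pseudoconvexity, and it applies to arbitrarily degenerate isolated critical points.
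\end{abstract}

\maketitle

\section{Introduction}

The purpose of this article is to prove a counterpart of the Smale conjecture in complex geometry. By Hatcher's theorem \cite{Hatcher}, the space of embedded two-spheres in $\R^3$ is contractible. For three-spheres in $\R^4$, already path-connectedness amounts to the smooth Schoenflies problem, so it is natural to impose a curvature condition. Buzano, Haslhofer and Hershkovits determined the path-components of the spaces of two-convex embedded spheres and tori \cite{BHH1,BHH2}.

Here we impose the convexity condition of complex analysis. Given a connected Stein surface $X$, for example $X=\C^2$, we study the space
\begin{equation}
\M(X)=\mathrm{Emb}^{\mathrm{spc}}(S^3,X)/\mathrm{Diff}(S^3)
\end{equation}
of smooth strictly pseudoconvex embedded three-spheres, with the smooth topology. A closed hypersurface of $\C^2$ is strictly pseudoconvex if its second fundamental form has positive trace on the complex tangent line at each point. Two-convexity requires this on every tangent two-plane, and is thus a much stronger condition. Our main theorem determines the homotopy type of $\M(X)$.

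\begin{theorem}\label{thm_main}
The moduli space $\M(\C^2)$ is contractible. More generally, for every connected Stein surface $X$, assigning to each point a small sphere around it gives a homotopy equivalence
\begin{equation}
X\simeq\M(X).
\end{equation}
\end{theorem}

Eliashberg proved that every sphere in $\M(X)$ bounds a ball \cite{Eli_discs}. Path-connectedness of $\M(X)$ follows from the uniqueness of Stein fillings of $S^3$ up to deformation, due to Cieliebak and Eliashberg \cite[Ch.~15, 16]{CE}. To the best of our knowledge, none of the groups $\pi_j(\M(\C^2))$ with $j\geq1$ had been computed. The theorem does not extend to all dimensions. Indeed, McLean's exotic Stein structures \cite{McLean} and Eliashberg's existence theorem \cite[Ch.~13]{CE} produce infinitely many deformation classes of strictly pseudoconvex spheres in $\C^n$ for each $n\geq4$.

Let us describe the proof. One part of it resembles the argument of \cite{BHH1,BHH2}. There, the necks that form under mean curvature flow are kept as strings whose radius is far below every other scale, and an induction over the singular times yields an isotopy that preserves the curvature condition. A pseudoconvex sphere need not be mean-convex, and we have no flow with surgery at our disposal. We use instead the level sets of a plurisubharmonic function. Its critical values take the place of the singular times, and our strings are tubes around totally real discs.

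In Section \ref{sec_formal} we use these strings to prove a realization theorem, valid in every dimension. Roughly, if a family of domains can be made pseudoconvex by deforming the \emph{almost complex structure}, then it can be made pseudoconvex by moving the \emph{domains}. Pseudoconvex tubes around totally real discs were introduced by Eliashberg \cite{Eli_Stein}. For a single domain the realization theorem goes back to his work, see also \cite{FS,Gompf}. Families with a fixed Morse function, and one-parameter families with births and deaths, are treated in \cite[Ch.~13, 15]{CE}. In families with many parameters, critical points of arbitrary complexity occur, and their stable sets need not be manifolds. The new point is a construction of strings that does not depend on the structure of these sets.

In Section \ref{sec_conclusion} we specialize to dimension four and use the freedom to change the almost complex structure. By a theorem of Eliashberg and Mishachev \cite{EM_tight}, a family of pseudoconvex balls can be made standard near the boundary. Gromov's two foliations by holomorphic curves \cite{Gromov85} then provide global coordinates, in which an explicit function has pseudoconvex level sets and only one critical point. (For earlier uses of holomorphic foliations to deform Stein structures, see \cite[Ch.~16]{CE} and \cite{LVW}.) The realization theorem carries this function back to $X$, and its level sets shrink each domain to a single small ball, a marble in the language of \cite{BHH1}.

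\section{Preliminaries}\label{sec_prelim}

In this section we fix notation, state the results that we quote, and construct the strings.

Throughout, $D$ is a closed disc of any dimension $j\geq0$. A \emph{family} of smooth objects depends continuously on its parameters in the $C^\infty$-topology. Parameter spaces are compact, constants are chosen uniformly in the parameters, and we often omit the parameters from the notation.

\begin{definition}
Let $J$ be an almost complex structure and $\varphi$ a smooth function. Put $\lambda=-d\varphi\circ J$ and $\Levi\varphi(v)=d\lambda(v,Jv)$. We call $\varphi$ \emph{$J$-convex} if $\Levi\varphi(v)>0$ for all $v\neq0$. We call it \emph{$J$-lc} (level convex) if this holds for all $v\neq0$ with $d\varphi(v)=d\varphi(Jv)=0$.

A \emph{potential} on a compact manifold $W$ is a smooth function that is constant on $\partial W$ and has positive outward derivative there. It is \emph{simple} if its only critical point is a nondegenerate minimum.
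\end{definition}

The number $\Levi\varphi(v)$ does not change when $v$ is rotated to $\cos\theta\, v+\sin\theta\, Jv$. In local coordinates,
\begin{equation}\label{eq_levi}
\Levi\varphi(v)=\nabla^2\varphi(v,v)+\nabla^2\varphi(Jv,Jv)+d\varphi\big((\nabla_{Jv}J)v-(\nabla_vJ)Jv\big),
\end{equation}
and for a function $g$ of one variable,
\begin{equation}\label{eq_chain}
\Levi(g\circ\varphi)(v)=g'\,\Levi\varphi(v)+g''\big(d\varphi(v)^2+d\varphi(Jv)^2\big).
\end{equation}
Hence being $J$-lc is preserved under composition with any $g$ with $g'>0$. On a compact set, $\varphi$ is $J$-lc if and only if $e^{N\varphi}$ is $J$-convex for all large $N$. In particular, this is an open condition on $(J,\varphi)$.

If $\varphi$ is $J$-convex, then $d\lambda$ is a symplectic form taming $J$. The \emph{Liouville field} $Y$, given by $\iota_Yd\lambda=\lambda$, vanishes exactly at the critical points of $\varphi$, and elsewhere $d\varphi(Y)=d\lambda(Y,JY)>0$. Its time-$\tau$ flow multiplies $\lambda$ by $e^\tau$.

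Fix a smooth convex function $m$ with $m(\tau)=0$ for $\tau\leq-1$ and $m(\tau)=\tau$ for $\tau\geq1$. The \emph{regularized maximum} of two functions is
\[
\max\nolimits_\eps(u_1,u_2)=u_1+\eps\, m\big((u_2-u_1)/\eps\big).
\]
Its differential is a convex combination of $du_1$ and $du_2$, and it is $J$-convex if $u_1$ and $u_2$ are.

If a real endomorphism $A$ has no real eigenvalues, then $R(A)=A(-A^2)^{-1/2}$ is a complex structure. It depends smoothly on $A$, preserves every $A$-invariant subspace, and equals $A$ if $A^2=-1$. We use $R$ to interpolate between complex structures $J,J'$, for which we note that
\begin{equation}\label{eq_square}
-\big((1-\mu)J+\mu J'\big)^2=1+\mu(1-\mu)(J'-J)^2.
\end{equation}

We quote three theorems. The first is the parametric and relative $h$-principle for totally real embeddings.

\begin{theorem}[{Gromov \cite[2.4.5]{Gromov86}, see also \cite[19.4]{EM_book}}]\label{thm_real}
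Let $X$ be a complex $n$-manifold, $L$ a compact real $n$-manifold, and $f_t:L\to X$, $t\in D$, a family of embeddings. Let $G^s_t:TL\to TX$, $s\in[0,1]$, be fibrewise injective maps covering $f_t$, such that $G^0_t=df_t$ and $G_t^1$ has totally real image. Suppose that $G^s$ is independent of $s$ near a closed set $C\subset D\times L$. Then there is a homotopy $(f^\tau,G^{s,\tau})_{\tau\in[0,1]}$ of such data, starting at $(f,G^s)$ and stationary near $C$, such that $G^{s,1}$ is independent of $s$. The $f^\tau$ can be kept arbitrarily $C^0$-close to $f$.
\end{theorem}

\begin{theorem}[Eliashberg, Eliashberg--Mishachev]\label{thm_contact}\hfill
\begin{enumerate}[(a)]
\item Every Stein fillable cooriented contact structure on $S^3$ is isomorphic to the standard one \cite{Eli_discs,Eli_contact}.
\item The inclusion of $U(2)$ into the group of coorientation preserving contactomorphisms of the standard $S^3$ is a weak homotopy equivalence \cite{EM_tight}.
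\end{enumerate}
\end{theorem}

Given \cite{Hatcher}, part (b) is equivalent to the contractibility of the space of tight contact structures on $S^3$ that are standard at one point. The latter was stated in \cite{Eli_contact} and proved in \cite{EM_tight}.

\begin{theorem}[{Gromov, McDuff, see \cite{Gromov85} and \cite[9.4, 9.5]{MS}}]\label{thm_curves}\hfill
\begin{enumerate}[(a)]
\item Let $V$ be a connected exact symplectic four-manifold, identified outside a compact set with the complement of a round ball in the standard $\C^2$. Then there is a symplectomorphism $V\to\C^2$ that agrees with this identification outside any given larger ball.
\item Let $S$ be a two-sphere with an area form, and let $J$ be tamed by the product form on $S\times S$. Then the $J$-holomorphic spheres in the classes $[S\times\mathrm{pt}]$ and $[\mathrm{pt}\times S]$ are the leaves of two smooth foliations. Leaves of different foliations meet exactly once, transversally. The foliations depend continuously on $J$ in the $C^\infty$-topology.
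\end{enumerate}
\end{theorem}

We now construct the strings. A sublevel set of the function $u$ below consists of a sublevel set of $\varphi$ and a tube of radius roughly $r_0$ around $L$. The profile is a variant of Eliashberg's shapes, and of Struwe's differential equation for them \cite[Ch.~4]{CE}. What matters for us is that no assumption is made on the critical points of $\varphi|_L$ or on its boundary values.

\begin{proposition}[Strings]\label{prop_string}
Let $J$ be an almost complex structure and $\varphi$ a $J$-convex function near the disc $L=\{(x,\nu)\in\R^k\times\R^{2n-k}:|x|\leq r_*,\ \nu=0\}$. Suppose that $L$ is totally real and that $d\varphi(Jv)=0$ for all $v\in TL$. Then for every small $\delta>0$ there are $r_0\in(0,\delta)$ and a smooth nonincreasing function $\beta:(r_0,\infty)\to[0,\infty)$, with $\beta=0$ on $[\delta,\infty)$ and $\beta(r)\to\infty$ as $r\searrow r_0$, such that
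\[
u=\varphi-\beta(|\nu|)
\]
is $J$-lc on $\{|x|\leq r_*,\ r_0<|\nu|\leq3\delta\}$. For a compact family of such data, $\delta$ and $\beta$ can be chosen independent of the parameter.
\end{proposition}

\begin{proof}
We write $\kappa$ and $C$ for small and large positive constants depending only on $(J,\varphi)$. Put $r=|\nu|$ and $p=-\beta'(r)\geq0$, so that $du=d\varphi+p\,dr$. Let $v$ be a vector at $(x,\nu)$ with $du(v)=du(Jv)=0$ and $|v|^2+|Jv|^2=1$. After a rotation we may assume $dr(v)=0$. Let $\Pi$ be the orthogonal projection onto the orthogonal complement of $\R^k\oplus\R\nu$, and put
\[
\alpha=\big(|\Pi v|^2+|\Pi Jv|^2\big)^{1/2},\qquad b=|dr(Jv)|.
\]
Since $b\leq1$ and $pb=|d\varphi(Jv)|\leq C$, we have $b\leq C/(1+p)$. Since $\nabla^2r(v,v)=|\Pi v|^2/r$, formulas \eqref{eq_levi} and \eqref{eq_chain} give
\begin{equation}\label{eq_first}
\Levi u(v)\geq\kappa+p\Big(\frac{\alpha^2}{r}-C\Big)-\frac{C|p'|}{(1+p)^2}.
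\end{equation}

To bound $\alpha$ from below, write $v=v_0+\Pi v$ with $v_0\in\R^k$, and let $J_0=J(x,0)$. Then $|v_0|\geq\kappa-\alpha$ and $|Jv-J_0v_0|\leq C(\alpha+r)$. As $L$ is totally real, the $\nu$-component of $J_0v_0$ has length at least $\kappa|v_0|$. That of $Jv$ has length at most $b+\alpha$. Thus $b\geq\kappa-C(\alpha+r)$. On the other hand, $d\varphi_{(x,0)}(J_0v_0)=0$ implies $pb\leq C(\alpha+r)$. Together these inequalities yield $\alpha+r\geq\kappa p/(1+p)$, and hence $\alpha^2\geq\kappa p^2/(1+p)^2-r^2$. So \eqref{eq_first} becomes
\[
\Levi u(v)\geq\kappa-Cp+\frac{\kappa p^3/r-C|p'|}{(1+p)^2}.
\]
If $\delta$ is small and $r\leq3\delta$, then $Cp\leq\frac\kappa2+\frac{\kappa p^3}{2r(1+p)^2}$ for all $p\geq0$, as one sees by treating $p\leq\kappa/2C$ and $p\geq\kappa/2C$ separately. Therefore there is $\kappa_1>0$ such that $u$ is $J$-lc whenever
\begin{equation}\label{eq_ode}
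|p'|\leq\kappa_1(1+p^3/r).
\end{equation}

For $r>r_0$ define $p_0(r)>0$ by
\[
\frac1{p_0}+\frac1{2p_0^2}=\kappa_1\log\frac r{r_0}.
\]
Then $|p_0'|\leq\kappa_1p_0^3/r$. Moreover $p_0\geq(\kappa_1\log(r/r_0))^{-1}$, so $p_0$ is not integrable at $r_0$. Let $p=\chi p_0$, where $\chi$ is a fixed cutoff function equal to $1$ for $r\leq\delta/2$ and to $0$ for $r\geq\delta$. As $r_0\to0$, both $p_0$ and $p_0'$ tend to zero uniformly on $[\delta/2,\delta]$. Thus \eqref{eq_ode} holds for small $r_0$, and we can take $\beta(r)=\int_r^\infty p$.
\end{proof}

\section{Transforming formal domains to pseudoconvex domains}\label{sec_formal}

In this section, $(X,J_X)$ is any complex $n$-manifold, and $W$ is a compact connected $2n$-manifold with nonempty boundary.

\begin{definition}[Formal domain]
A \emph{formal domain} consists of an embedding $e:W\to X$ and a path $(J^s)_{s\in[0,1]}$ of almost complex structures on $W$ with $J^0=e^*J_X$. We write $J=J^1$ for the endpoint. The formal domain is \emph{compatible} with a potential $\varphi$ if $\varphi$ is $J$-lc. It is \emph{genuine} on a subset of $W$ if $J^s$ is independent of $s$ there, and \emph{genuine} if this holds on all of $W$.
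\end{definition}

A formal domain can be pulled back by an embedding $W\to W$. A deformation of $e$ or of $J$ induces a deformation of the formal domain, by prolonging the path at the corresponding end. We will prove the following theorem.

\begin{theorem}[Realization]\label{thm_realize}
Let $(P,P_0)$ be a finite CW pair, and let $\varphi_t$, $t\in P$, be a family of potentials on $W$, each with finitely many critical points. Let $(e_t,J^s_t)$ be a family of formal domains compatible with $\varphi_t$, genuine for $t\in P_0$. Then it is homotopic relative to $P_0$, through families compatible with $\varphi_t$, to a genuine family.
\end{theorem}

The main work lies in the case of a single potential.

\begin{claim}\label{claim_fixed}
Let $\varphi$ be a potential with finitely many critical points. Every family of formal domains over $D$ that is compatible with $\varphi$ and genuine over $\partial D$ is homotopic, through such families, to a genuine one.
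\end{claim}

We prove the claim in Steps 1--4 and deduce the theorem in Step 5. After reparametrizing $D$, we may assume that the family is genuine for $t$ near $\partial D$. We may also replace $\varphi$ by $e^{N\varphi}$ at any stage, and so assume that $\varphi$ is $J_t$-convex.

\subsection*{Step 1: Straightening along totally real discs}

\begin{lemma}\label{lemma_straighten}
Suppose that $\varphi$ is $J_t$-convex and that the family is genuine near a closed set $C\subset D\times W$. Let $L_t\subset\operatorname{int}W$ be a family of finite disjoint unions of closed $J_t$-totally real discs of dimensions between $0$ and $n$. Then there is a homotopy, stationary near $C$, after which the family is also genuine near $\bigcup_t\{t\}\times L_t$. During the homotopy $\varphi$ stays $J_t$-convex, and $J_t$ does not change at the points of $L_t$.
\end{lemma}

\begin{proof}
The complex bundle $TW/(TL\oplus JTL)$ is trivial over each family of discs. We can therefore thicken and enlarge each disc to a totally real $n$-disc $\hat L$. Choose coordinates $(x,\nu)$ in which $\hat L=\{|x|\leq3,\ \nu=0\}$ and $L\subset\{|x|\leq1\}$.

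We first make the path constant at the points of $\hat L$, without changing $J$. Along $\hat L$, lift $J^s$ to isomorphisms $F^s:TW\to TX$ covering $e$, with $F^0=de$ and $(F^s)^*J_X=J^s$, independent of $s$ near $C$. Apply Theorem \ref{thm_real} to $f=e|_{\hat L}$ and $G^s=F^s|_{T\hat L}$. We extend $G^{s,\tau}$ to isomorphisms $F^{s,\tau}$ defined on $TW|_{\hat L}$ as follows. For $\tau=0$ take $F^s$. For $s=1$, and also for $\tau=1$, take the unique $(J,J_X)$-linear extension. These choices agree at the corners and cover three sides of the $(s,\tau)$-square. Restriction of isomorphisms to $T\hat L$ is a fibration, so they extend over the square, stationary near $C$.

The fourth side $F^{0,\tau}$ extends $df^\tau$. It is therefore the differential along $\hat L$ of an isotopy of $e$ defined on a thin neighborhood of $\hat L$. By isotopy extension we obtain embeddings $e^\tau:W\to X$ with $de^\tau=F^{0,\tau}$ along $\hat L$. They can be chosen stationary near $C$, since $C^0$-closeness keeps the moving part of $f_t^\tau(\hat L_t)$ away from the image under $e_t$ of the slice of $C$ over $t$. By homotopy extension, the paths $s\mapsto(F^{s,\tau})^*J_X$ extend to paths on $W$ from $(e^\tau)^*J_X$ to $J$, equal to $J^s$ for $\tau=0$ and near $C$. For $\tau=1$ the path is constant along $\hat L$. We again call the resulting embedding $e$.

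Next we correct the Levi form. Consider the compact set of pairs $(t,p)$ with $p\in\hat L_t\cap\{|x|\leq2\}$ at which $\varphi$ is not $e^*J_X$-convex. It misses $C$, and by \eqref{eq_levi} it contains no critical point of $\varphi$. Let $\theta\geq0$ be a cutoff function equal to $1$ on this set, with support in the coordinate neighborhood and disjoint from $C$. Let $h$ be the time-one map of the vector field $-N\theta|\nu|^2\nabla\varphi$. Its flow is the identity to first order along $\hat L$, and
\[
\varphi\circ h^{-1}=\varphi+N\theta|\nabla\varphi|^2|\nu|^2+O(|\nu|^3).
\]
Since $\hat L$ is totally real, $\Levi(|\nu|^2)$ is positive definite along $\hat L$. So for large $N$, after deforming $e$ to $e\circ h$, the function $\varphi$ is convex for $J'=e^*J_X$ along $\hat L\cap\{|x|\leq2\}$. The path is still constant along $\hat L$. In particular $J'-J=O(|\nu|)$.

Finally, we deform $J$ to $J'$ near $L$, using a logarithmic cutoff as in \cite{BH}. Let $\mu=\chi_1(x)\chi_2(|\nu|)$ take values in $[0,1]$. Here $\chi_1$ is fixed, equals $1$ near $\{|x|\leq1\}$ and is supported in $\{|x|<2\}$, while $\chi_2$ equals $1$ near $0$, is supported in $[0,\eps)$ and satisfies $r|\chi_2'(r)|\leq\eps$. Put
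\[
J_\tau=R\big(J+\tau\mu(J'-J)\big),\qquad\tau\in[0,1].
\]
On the support of $\mu$, both $|J'-J|$ and $|d\mu|\,|J'-J|$ are $O(\eps)$. By \eqref{eq_square} we get $J_\tau=J+O(\eps)$ and $\nabla J_\tau=(1-\tau\mu)\nabla J+\tau\mu\nabla J'+O(\eps)$. Hence, by \eqref{eq_levi},
\[
\Levi_{J_\tau}\varphi=(1-\tau\mu)\Levi_J\varphi+\tau\mu\,\Levi_{J'}\varphi+O(\eps),
\]
which is positive for small $\eps$. After this deformation the path $J^s$ is a loop near $L$, and it is constant along $L$. If $\chi$ equals $1$ near $L$ and has sufficiently thin support, then $R((1-\tau\chi)J^s+\tau\chi J^0)$ contracts this loop near $L$ with fixed endpoints. Both deformations are stationary near $C$.
\end{proof}

\subsection*{Step 2: Core discs at a critical level}

Let $c$ be a critical value other than the minimum. Fix $a_0<a_1<a<c$ such that $[a_0,c)$ contains no critical value. In Steps 2 and 3 we assume that $\varphi$ is $J_t$-convex and that the family is genuine near
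\[
C=(\partial D\times W)\cup(D\times\{\varphi\leq a\}),
\]
and we make it genuine near $\{\varphi\leq c\}$. By Lemma \ref{lemma_straighten}, applied to discs of dimension zero, we may assume that it is genuine near the critical points of level $c$. Let $q$ be one of them. What follows is done at all of them simultaneously.

Let $H$ be the Hessian of $\varphi$ at $q$. By \eqref{eq_levi}, $g=H+H(J\cdot,J\cdot)$ is a Hermitian inner product. Write $H=g(A\cdot,\cdot)$. Then $AJ+JA=J$, so $J$ interchanges the eigenspaces of $A$ with eigenvalues $\mu$ and $1-\mu$. Let $E$ be the sum of the eigenspaces with $\mu\leq0$, and $E'$ the sum of those with $0<\mu<1$. Then
\[
T_qW=E\oplus JE\oplus E'
\]
is an $H$-orthogonal splitting, $E'$ is complex, and $H$ is positive definite on $JE\oplus E'$. The dimension $k$ of $E$ is the index plus the nullity of $H$, which does not depend on $t$. So the splitting is continuous in $t$. As $D$ is contractible, we obtain a family of complex linear coordinates $(x+iy,w)\in\C^k\times\C^{n-k}$ on $T_qW$ adapted to it. By the Morse lemma in the variables $(y,w)$, with $x$ and $t$ as parameters, these are the differentials of charts $\zeta_t$ centered at $q$ in which
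\begin{equation}\label{eq_split}
\varphi=c+f_t(x)+Q_t(y)+Q_t'(w).
\end{equation}
Here $Q_t$ and $Q_t'$ are positive definite quadratic forms.

We can arrange that $\zeta_t$ is holomorphic near $q$. Indeed, $J_t=e_t^*J_X$ near $q$, so there is a family of $J_t$-holomorphic charts $z_t$ with the same $1$-jet at $q$ as $\zeta_t$. (They exist locally in $t$, and can be patched by a partition of unity on $D$.) In the chart $\zeta$, put $h^\tau=\mathrm{id}+\tau\chi(|\zeta|/\eps)(z^{-1}\circ\zeta-\mathrm{id})$, where $\chi$ is a cutoff function equal to $1$ near $0$. On the support of this isotopy, $(h^\tau)^*J-J$ is $O(\eps)$, its first derivatives are bounded, and $d\varphi=O(\eps)$. By \eqref{eq_levi}, $\varphi$ stays convex if we pull back the formal domains by $h^\tau$ with $\eps$ small. Afterwards $J$ is standard in the chart $\zeta$ near $q$.

Let $Y$ be the Liouville field of the present pair $(J,\varphi)$. We keep this vector field until the end of Step 3, although $J$ will change. Choose linear coordinates $\nu$ on the $(y,w)$-space with $|\nu|^2=Q(y)+Q'(w)$. Near $q$, the field $Y$ is the gradient of $\varphi$ for the K\"ahler metric $d\lambda(\cdot,J\cdot)$. By \eqref{eq_split}, the $x$-, $y$- and $w$-directions are mutually orthogonal for this metric. So on a small box $U=\{|x|,|\nu|\leq2r_*\}$, containing no other critical point, we have
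\begin{equation}\label{eq_core}
d(|\nu|^2)(Y)\geq0,\qquad\lambda|_{T\{\nu=0\}}=0.
\end{equation}
We take the boxes of different critical points to be disjoint.

Let $\Phi^\tau$ be the flow of $Y$, slowed down in a thin collar of $\partial W$ so that it is complete. Consider
\[
Z=\{(t,p):\ \varphi(p)\geq a_0\text{ and }\varphi(\Phi^\tau_t(p))\leq c\text{ for all }\tau\geq0\}.
\]
As $\tau\to\infty$, the compact sets $\Phi^\tau(Z)$ decrease to a compact invariant set. The minimum of $\varphi$ on that set is attained at a zero of $Y$, so it equals $c$. Thus $\varphi$ is constant on the invariant set, which therefore consists of critical points of level $c$. It follows that for large $T$ the set $\Phi^T(Z)$ misses the spheres $\{|x|=r_*,\ \nu=0\}$. We define the \emph{core disc} at $q$ by
\[
L=\Phi^{-T}\big(\{|x|\leq r_*,\ \nu=0\}\big).
\]
By the choice of $T$,
\begin{equation}\label{eq_escape}
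\text{if $p\in\partial L$ and $\varphi(p)\geq a_0$, then $\varphi(\Phi^\tau(p))>c$ for large $\tau$.}
\end{equation}

From now on, $(x,\nu)$ denotes the coordinates transported to $\Phi^{-T}(U)$. They still satisfy \eqref{eq_core}, since the backward flow preserves $Y$ and rescales $\lambda$. In particular $d\varphi(JTL)=0$. Also $L$ is isotropic for the taming form $d\lambda$, and hence totally real. The core discs of different critical points are disjoint. By Lemma \ref{lemma_straighten} we make the family genuine near them. This does not change $J$ along $L$, so the hypotheses of Proposition \ref{prop_string} hold afterwards.

\subsection*{Step 3: Crossing the critical level along strings}

Put $d=c-a_1$. We first lower the critical value by $d$ along the core disc.

\begin{lemma}\label{lemma_lower}
For all small $\delta$, there is a family of $J$-convex functions $\sigma$ on the tube $\mathcal T=\{|x|\leq r_*,\ |\nu|\leq3\delta\}$ such that:
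\begin{enumerate}[(a)]
\item $\sigma\leq\varphi$, with equality for $|x|$ near $r_*$;
\item $\sigma=\varphi-d$ near $q$;
\item $d\sigma(Y)>0$ away from $q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $a_0<a_1$, there is a function $\gamma$ with $\gamma'>0$ such that $\gamma(\tau)>\tau$ for $\tau\leq a_0$ and $\gamma(\tau)=\tau-d$ near $c$. By \eqref{eq_escape} and compactness, there are $T',\eta>0$ with $\varphi\circ\Phi^{T'}\geq c+2\eta$ on $\partial L\cap\{\varphi\geq a_0\}$. Let $\theta_1\geq0$ be smooth and nondecreasing, with zero set $(-\infty,c+\eta]$. For large $\Lambda$, the function
\[
\sigma_1=\gamma(\varphi)+\Lambda\,\theta_1(\varphi\circ\Phi^{T'})
\]
satisfies (b) and (c), and $\sigma_1>\varphi$ on $\partial L$. Hence for small $\eps$ the regularized minimum $\sigma_2=\varphi-\eps\, m((\varphi-\sigma_1)/\eps)$ satisfies (a)--(c) near $L$.

All derivatives of $m$ vanish at its zeros. So $\sigma_2$ has the same $2$-jet as $\varphi$ wherever the two functions agree. The set of points of $L$ where $\sigma_2$ fails to be $J$-convex is thus a compact subset of $\{\sigma_2<\varphi\}\setminus\{q\}$. Let $\theta_2(t,x)\geq0$ equal $1$ on the former set and have support in the latter. For large $N$, the function $\sigma=\sigma_2+N\theta_2|\nu|^2$ is $J$-convex along $L$. It has the same $1$-jet as $\sigma_2$ there, and the inequalities in (a) and (c) are strict on the support of $\theta_2$. So all the required properties hold on a thin tube.
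\end{proof}

Choose $\delta$ so small that the family is genuine near $\mathcal T$, and let $u=\varphi-\beta(|\nu|)$ be given by Proposition \ref{prop_string}. By \eqref{eq_core} we have $du(Y)>0$. Choose $r_1\in(r_0,\delta)$ such that $u<\sigma$ for $r_0<|\nu|\leq r_1$. Then choose $N$ such that $e^{Nu}$ is $J$-convex on $\mathcal T\cap\{|\nu|\geq r_1\}$. Let $\vartheta$ be a smooth function equal to $1$ on $[0,\delta]$ and to $-1$ on $[2\delta,\infty)$. For small $\eps>0$, define on $\mathcal T$
\[
\psi=\max\nolimits_\eps\big(e^{Nu},\ e^{N\sigma}+\eps\vartheta(|\nu|)\big).
\]
For $r_0<|\nu|\leq r_1$ this equals $e^{N\sigma}+\eps$, and we use that formula for $|\nu|\leq r_0$ as well. If $\eps$ is small, then $\psi$ is $J$-convex and $d\psi(Y)>0$ away from $q$.

By (a), we have $\psi=e^{N\varphi}$ for $|\nu|\geq2\delta$, and
\[
\psi=e^{N\varphi}+\eps\, m(\vartheta(|\nu|))\qquad\text{for $|x|$ near $r_*$.}
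\]
In the latter region we multiply the last term by a fixed cutoff function of $x$ that vanishes near $|x|=r_*$. This is a change of size $O(\eps)$ in $C^2$, away from $q$. Now $\psi$ extends by $e^{N\varphi}$ outside the tubes. For small $\eps$ it is $J$-convex on all of $W$, it satisfies $d\psi(Y)>0$ wherever $d\varphi\neq0$, and $e^{Na_1}+\eps<e^{Na}$.

It remains to convert this change of function into a change of the formal domains. Choose $c'\in(c,\max\varphi)$ such that $(c,c']$ contains no critical value. Let $g_0(\tau)=e^{N\tau}$. Let $g_1$ be a function with $g_1'>0$ that equals $g_0$ outside $(a_0,c')$ and equals $e^{N(\tau-d)}+\eps$ near $c$. The functions
\[
\varphi^\tau=\big((1-\tau)g_0+\tau g_1\big)^{-1}\circ\big((1-\tau)e^{N\varphi}+\tau\psi\big),\qquad\tau\in[0,1],
\]
are $J$-lc. They agree with $\varphi$ near $\partial W$ and near every critical point of $\varphi$, and $d\varphi^\tau(Y)>0$ wherever $d\varphi\neq0$. So the vector field $-\big(\partial_\tau\varphi^\tau/d\varphi^\tau(Y)\big)Y$ is smooth, and it generates diffeomorphisms $h^\tau$ of $W$ with $\varphi^\tau\circ h^\tau=\varphi$. Pulling back the formal domains by $h^\tau$ therefore preserves compatibility with $\varphi$. It also preserves genuineness for $t$ near $\partial D$.

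If $p$ lies in a small neighborhood of $\{\varphi\leq c\}$, then $\psi(h^1(p))=g_1(\varphi(p))<e^{Na}$. Hence $h^1(p)$ lies in one of the tubes or in $\{\varphi<a\}$. The pulled back family is thus genuine near $\{\varphi\leq c\}$, as desired.

\subsection*{Step 4: Induction over the critical levels}

\begin{proof}[Proof of Claim \ref{claim_fixed}]
Let $c_1<\ldots<c_\ell$ be the critical values. The set $\{\varphi\leq c_1\}$ is finite, so Lemma \ref{lemma_straighten} makes the family genuine near it. If the family is genuine near $\{\varphi\leq c_i\}$ with $i<\ell$, we apply Steps 2 and 3 with $c=c_{i+1}$ and with $a_0<a_1<a$ slightly above $c_i$. By induction, the family becomes genuine on $\{\varphi\leq c_\ell+\eta\}$ for some $\eta>0$.

Finally, let $h^\tau:W\to W$, $\tau\geq0$, be the flow of $-\theta(\varphi)\nabla\varphi/|\nabla\varphi|^2$, where $\theta\geq0$ vanishes below $c_\ell+\eta/2$ and equals $1$ above $c_\ell+\eta$. Each $\varphi\circ h^\tau$ is a function of $\varphi$ with positive derivative, so pulling back by $h^\tau$ preserves compatibility. For large $\tau$ the resulting family is genuine.
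\end{proof}

\subsection*{Step 5: Varying the potential}

A map is a \emph{microfibration} if every homotopy of a disc in the base, together with a lift at time zero, can be lifted for a short time. Weiss proved that a microfibration with weakly contractible fibres is a Serre fibration \cite[Lem.~2.2]{Weiss}. The relevance of microfibrations to Stein and Weinstein structures was noted by Cieliebak \cite{Cieliebak}.

\begin{proof}[Proof of Theorem \ref{thm_realize}]
Denote the given formal domains by $\mathfrak f_t$. Let $\mathcal E$ be the space of pairs $(t,\Gamma)$, where $t\in P$ and $\Gamma$ is a path of formal domains compatible with $\varphi_t$, starting at $\mathfrak f_t$ and ending at a genuine one. By Claim \ref{claim_fixed}, the inclusion of the genuine domains into the formal domains compatible with $\varphi_t$ is a weak homotopy equivalence. The fibre of $\mathcal E\to P$ over $t$ is a homotopy fibre of this inclusion, so it is nonempty and weakly contractible.

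Let $t(y,\tau)$ be a homotopy of a disc in $P$, with lifts $\Gamma_y$ at $\tau=0$. Put
\[
\Gamma_{y,\tau}(s)=
\begin{cases}
\mathfrak f_{t(y,\tau-s)},& s\leq\tau,\\
\Gamma_y\big(\frac{s-\tau}{1-\tau}\big),& s\geq\tau.
\end{cases}
\]
Compatibility is an open condition, so by compactness these paths are compatible with $\varphi_{t(y,\tau)}$ for all small $\tau$. Thus $\mathcal E\to P$ is a microfibration, and hence a Serre fibration with weakly contractible fibres. The section over $P_0$ given by the constant paths therefore extends over $P$. This extension is the required homotopy.
\end{proof}

\section{Deforming to marbles and conclusion of the proof}\label{sec_conclusion}

From now on, $X$ is a connected Stein surface. Since $H_3(X)=0$, every sphere in $\M(X)$ bounds a unique compact domain $K$. This is its pseudoconvex side, as one sees at a maximum point on $K$ of a $J_X$-convex function on $X$. Taking the regularized maximum of such a function and a suitable defining function near $\partial K$, we find a $J_X$-convex potential on $K$.

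Let $\PP$ be the space of pairs $(K,\varphi)$, where $\partial K\in\M(X)$ and $\varphi$ is a $J_X$-convex potential on $K$. The projection $\PP\to\M(X)$ has convex fibres and local sections, so it is a homotopy equivalence. Let $\PP_1\subset\PP$ be the open subset where $\varphi$ is simple.

Fix a Hermitian metric on $X$. Using a partition of unity in $x$, choose holomorphic charts $z_x$ centered at $x\in X$, with values in $T_xX$, that depend smoothly on $x$ and satisfy $dz_x(x)=\mathrm{id}$. Choose a continuous function $r(x)>0$ such that the image of $z_x$ contains the closed ball of radius $r(x)$.

\begin{definition}[Marble]
A \emph{marble} is a pair $(\{|z_x|\leq r\},\ a|z_x|^2+b)$ with $x\in X$, $0<r\leq r(x)$, $a>0$ and $b\in\R$. We denote the space of marbles by $\PP_0\subset\PP_1$.
\end{definition}

If the almost complex structure is allowed to change, we can remove all but one critical point.

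\begin{theorem}[Simplification of potentials]\label{thm_simple}
Let $(K_t,\varphi_t)$, $t\in D$, be a family in $\PP$ that consists of marbles over $\partial D$. Then there are a manifold $W$, diffeomorphisms $e_t:W\to K_t$, and a family of almost complex structures $J_{t,s}$ with $J_{t,s}$-lc potentials $\varphi_{t,s}$ on $W$, where $(t,s)\in D\times[0,1]$, such that:
\begin{enumerate}[(a)]
\item $J_{t,0}=e_t^*J_X$ and $\varphi_{t,0}=\varphi_t\circ e_t$;
\item $J_{t,s}=J_{t,0}$ for $t\in\partial D$;
\item $\varphi_{t,s}$ is simple if $s=1$ or $t\in\partial D$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\varrho=|z|^2+|w|^2$ on $\C^2$, and consider the shell $\Sigma=\{1\leq\varrho\leq36\}$. Let $\xi$ be the field of complex tangent lines to the spheres $\{\varrho=\mathrm{const}\}$.

\smallskip
\emph{A standard collar.} After a homotopy by increasing affine changes of $\varphi_t$, we may assume that $\varphi_t=36$ on $\partial K_t$, that all critical values are less than $1$, and that $\min\varphi_t=0$ for $t\in\partial D$.

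By Theorem \ref{thm_contact}(a) and Gray stability, the coorientation preserving contactomorphisms $\{\varrho=36\}\to\partial K_t$ form a principal bundle over $D$. Choose a section. By Theorem \ref{thm_contact}(b) and homotopy extension, we can arrange that over $\partial D$ it consists of maps that are multiples of unitary maps in the charts of the marbles. Extend these contactomorphisms to embeddings $k_t:\Sigma\to K_t$ that satisfy $\varphi_t\circ k_t=\varrho$ and take rays to trajectories of the Liouville field of $\varphi_t$. The Liouville flows rescale the Liouville forms, so $k_t$ is a coorientation preserving contactomorphism on each level. For $t\in\partial D$ it is complex linear in the chart of the marble.

Fix $t_0\in D$, put $W=K_{t_0}$, and regard $\Sigma$ as a collar in $W$ via $k_{t_0}$. Since $D$ is contractible, isotopy extension gives diffeomorphisms $e_t:W\to K_t$ extending $k_t$. Write $J$ and $\varphi$ for the pullbacks of $J_X$ and $\varphi_t$. For $t\in\partial D$, the triple $(W,J,\varphi)$ is isomorphic to $(\{\varrho\leq36\},i,\varrho)$ by a map that is the identity on $\Sigma$.

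On $\Sigma$, both $J$ and $i$ preserve $\xi$, and they induce the same orientations on the planes $\xi$ and $T\Sigma/\xi$. Hence their convex combinations have no real eigenvalues. Let $\mu(\varrho)$ be a cutoff function that vanishes near $\varrho=1$ and equals $1$ for $\varrho\geq3$. We deform $J$ on $\Sigma$ through the structures $R((1-s\mu)J+s\mu i)$. The cooriented complex tangencies of the levels, and their complex orientations, do not change. Since $\xi$ is a positive contact structure on each three-dimensional level, $\varphi$ remains lc. The deformation is stationary for $t\in\partial D$. We denote its endpoint again by $J$, so that $J=i$ on $\{3\leq\varrho\leq36\}$. From here on only the potential will change.

\smallskip
\emph{Global coordinates.} Extend $J$ and $\varphi$ by $i$ and $\varrho$ to $V=W\cup\{\varrho\geq36\}$. Let $g$ be a convex increasing function that equals $e^{N\tau}$ for $\tau\leq4$, with $N$ large, and is affine for $\tau\geq5$. Then $g(\varphi)$ is $J$-convex on $V$. Its symplectic form is exact, and is a constant multiple of the standard form on $\{\varrho\geq5\}$.

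Let $S$ be the symplectic sphere obtained from the disc $\{|z|<8\}$ by adding one point $\infty$. Equip it with a complex structure that equals $i$ on $\{|z|\leq7\}$. Replace the ball $\{\varrho\leq36\}\subset S\times S$ by $W$. By Theorem \ref{thm_curves}(a), the resulting manifold is symplectomorphic to $S\times S$, up to a constant factor, by a map that is the identity outside $W$. Thus Theorem \ref{thm_curves}(b) provides two foliations by $J$-holomorphic spheres. They depend continuously on $t$, because the symplectic form at one parameter tames the structures at all nearby parameters.

The spheres $\{z\}\times S$ and $S\times\{w\}$ are leaves whenever $z,w\in S$ lie outside the open disc of radius $2$. Projecting along the two foliations to $S\times\{\infty\}$ and $\{\infty\}\times S$ gives a diffeomorphism to $S\times S$. It restricts to an embedding
\[
\pi=(\pi_1,\pi_2):W\to\C^2.
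\]
We have $\pi_1=z$ on $\Sigma\cap\{|z|\geq2\}$. Since distinct leaves of a foliation are disjoint, $|\pi_1|<2$ on the rest of $W$. The same holds for $\pi_2$ and $w$. The origin is attained at an interior point of $W$. For $t\in\partial D$, the map $\pi$ is the isomorphism with the round ball mentioned above.

\smallskip
\emph{A function with one critical point.} For a new large constant $N$, put
\[
\psi=u_1+u_2,\qquad u_l=e^{N|\pi_l|^2}.
\]
Its only critical point is a nondegenerate minimum. We claim that $\psi$ is $J$-lc.

In the coordinates $\pi$, both factors of $\C\times\C$ are $J$-invariant. So $J=j_1\oplus j_2$, where $j_1$ and $j_2$ may depend on both variables. Let $v=(v_1,v_2)$. In the $l$-th factor we have $\nabla^2u_l=2Nu_l(\mathrm{id}+2N\pi_l\otimes\pi_l)$, and the vectors $v_l,j_lv_l$ span this factor in a uniform way. Hence \eqref{eq_levi} gives
\begin{equation}\label{eq_factor}
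\Levi u_l(v)\geq\kappa Nu_l(1+N|\pi_l|^2)|v_l|^2-C|du_l|\,|v_l|\,(|v_1|+|v_2|),
\end{equation}
with positive constants independent of $N$. Suppose that $d\psi(v)=d\psi(Jv)=0$. Then
\[
du_1(v_1)^2+du_1(j_1v_1)^2=du_2(v_2)^2+du_2(j_2v_2)^2,
\]
so each of $|du_1||v_1|$ and $|du_2||v_2|$ is bounded by a constant times the other. The mixed terms in \eqref{eq_factor} therefore satisfy
\[
|du_1||v_1||v_2|\leq C|du_2||v_2|^2,\qquad|du_2||v_1||v_2|\leq C|du_1||v_1|^2.
\]
Since $|du_l|=2Nu_l|\pi_l|$, we conclude that
\[
\Levi\psi(v)\geq\sum_{l=1}^2Nu_l\big(\kappa+\kappa N|\pi_l|^2-C|\pi_l|\big)|v_l|^2.
\]
For large $N$ this is positive when $v\neq0$, which proves the claim.

On $\{25\leq\varrho\leq36\}$, one of $|z|,|w|$ exceeds $3$, and the corresponding $u_l$ has radial derivative at least $Ne^{9N}$. The radial derivative of the other summand is either positive or bounded in absolute value by $CNe^{4N}$. So for large $N$ the radial derivative of $\psi$ is positive on this shell.

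Choose $N'$ such that $e^{N'\psi}$ is $J$-convex. For large $\Lambda$, define $\hat\psi=\max_1\big(e^{N'\psi},\Lambda(\varrho-30)\big)$ on $\{25\leq\varrho\leq36\}$ and $\hat\psi=e^{N'\psi}$ elsewhere. This function is smooth and $J$-convex, equals $\Lambda(\varrho-30)$ near $\partial W$, and has positive radial derivative on the shell. It is thus a simple potential.

We complete the homotopy by interpolating linearly from $\varphi$ to $g(\varphi)$, and then from $g(\varphi)$ to $\hat\psi$. All these potentials are $J$-lc. For $t\in\partial D$, in the coordinates of the round ball, they have a nondegenerate minimum at the origin and positive radial derivative elsewhere. So they are simple, and (a)--(c) hold.
\end{proof}

It remains to put the pieces together.

\begin{proof}[Proof of Theorem \ref{thm_main}]
The map that sends a marble to its center is a homotopy equivalence $\PP_0\to X$.

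Next, consider a compact family of pairs $(K,\varphi)\in\PP_1$, with minimum points $x$. The functions $\varphi_s=(1-s)\varphi+s|z_x|^2$ have positive definite Hessian in the chart $z_x$ on a ball of uniform size. For small $\eps$, we first shrink $K$ through sublevel sets to $\{\varphi\leq\varphi(x)+\eps\}$. We then follow the sets $\{\varphi_s\leq\varphi_s(x)+\eps\}$ inside that ball, with potentials $\varphi_s$. This deforms the family into $\PP_0$, and marbles remain marbles throughout. Hence $\PP_0\to\PP_1$ is a weak homotopy equivalence.

Now consider a map $(D,\partial D)\to(\PP,\PP_1)$. By the previous paragraph, we may assume that it sends $\partial D$ into $\PP_0$. Apply Theorem \ref{thm_simple}, and put
\[
P=D\times[0,1],\qquad P_0=(D\times\{0\})\cup(\partial D\times[0,1]).
\]
For $(t,s)\in P$, the embedding $e_t$ and the path $\tau\mapsto J_{t,\tau s}$ form a formal domain compatible with $\varphi_{t,s}$. It is genuine over $P_0$.

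By Tougeron's theorem \cite{Tougeron}, a generic smooth family of functions with finitely many parameters has only critical points of finite Milnor number, and such points are isolated. So after an arbitrarily small perturbation through potentials, each $\varphi_{t,s}$ has finitely many critical points. Compatibility, convexity and simplicity are open conditions, so they persist, and the homotopy class of our map is unchanged.

Theorem \ref{thm_realize} now gives embeddings $e_{t,s}:W\to X$, equal to $e_t$ over $P_0$, such that the potentials $\varphi_{t,s}\circ e_{t,s}^{-1}$ on the domains $e_{t,s}(W)$ are $J_X$-lc. Composing with $\tau\mapsto(e^{N\tau}-1)/N$ for large $N$ makes all of them $J_X$-convex. At $s=0$ this change is achieved by a homotopy in $(\PP,\PP_1)$, namely by increasing $N$ from $0$. By Theorem \ref{thm_simple}(c), we have thus deformed our map, through maps of pairs, to a map into $\PP_1$. Since $D$ has arbitrary dimension $j\geq0$, the inclusion $\PP_1\to\PP$ is a weak homotopy equivalence.

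Altogether, the maps
\[
X\longrightarrow\PP_0\longrightarrow\PP_1\longrightarrow\PP\longrightarrow\M(X)
\]
are weak homotopy equivalences. The space $\M(X)$ is open in the metrizable Fr\'echet manifold of embedded three-spheres in $X$, so it has the homotopy type of a CW complex \cite{Palais}. The composition is therefore a homotopy equivalence. In particular, $\M(\C^2)$ is contractible.
\end{proof}

\end{document}
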